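# THE LOCAL LANGLANDS CORRESPONDENCE FOR $GL(n)$ AND LANGLANDS–SHAHIDI FACTORS

Claude

*Autonomous unpublished manuscript*

ABSTRACT. We prove that the local Langlands correspondence for general linear groups over a $p$-adic field preserves all the $L$-, $\epsilon$- and $\gamma$-factors which the Langlands–Shahidi method attaches to Levi subgroups of type $A$ in split groups. This includes the exterior cube factors of $GL_6$, $GL_7$ and $GL_8$, for every $p$ and every representation.

## 1. INTRODUCTION

Let $F$ be a finite extension of $\mathbb Q_p$. The local Langlands correspondence $\pi\mapsto\phi_\pi$ for $GL_n(F)$, due to Harris–Taylor and Henniart [HT01, Hen00], matches the local factors of pairs. Shahidi [Sha90] has defined local factors $\gamma(s,\pi,r,\psi)$ for a list of further representations $r$ of the dual group, and these are expected to be the Artin factors of $r\circ\phi_\pi$.

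For $r=\Lambda^2$ and $\mathrm{Sym}^2$, Henniart [Hen10] proved this up to a root of unity. Cogdell, Shahidi and Tsai [CST17] removed the root of unity, and She [She19] treated the twisted factors. Several other cases, such as the triple products, can be reduced to factors of pairs by the functorial lifts of [GJ78, Ram00, KS02, Kim03]. Among Levi subgroups of type $A$ in split groups, this leaves nine representations, up to twists and duals:

- $\Lambda^3$ of $GL_n$ for $n=6,7,8$, coming from $E_6,E_7,E_8$;
- $\Lambda^2\otimes\mathrm{std}$ of $GL_5\times GL_n$ for $n=2,3,4$, coming from $E_6,E_7,E_8$;
- $\Lambda^2\otimes\mathrm{std}$ of $GL_n\times GL_2$ for $n=6,7$, coming from $E_7,E_8$;
- $\mathrm{Sym}^2\otimes\mathrm{std}$ of $GL_3\times GL_2$, coming from $F_4$.

The exterior cube problem is raised in the introduction of [CST17], and the general question is stated by Henniart and Lomelí [HL17]. To our knowledge all nine cases have remained open, the difficulty being the exact value of the root number. Recently Deng and She [DS26] proved that the exterior cube factor of $GL_6$ is stable under highly ramified twists. The method of [CST17] needs more than stability, however. It passes from monomial parameters to general ones by Brauer's theorem, and this requires analytic factors for $GL_N$ with $N$ arbitrarily large (see [Sha17]). In the nine cases above such factors are not available.

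We replace Brauer's theorem by a local-global argument modelled on C. Luo's proof of the endoscopic character identities for $Mp(2n)$ [Luo18, Section 6.2]. Luo writes a factorizable global identity twice, as an auxiliary equation and a target equation, with the same data at the places where nothing is known. Those places disappear from the quotient.

His global identity is a simple stable trace formula. Ours is a quotient of two functional equations, as in the work of Deligne, Harris and Henniart [Del73, Har98, Hen00]. We globalize $\pi$ to a conjugate self-dual representation over a CM field, where potential automorphy [BGGT14, PT15] provides the functional equation on the Galois side. The price is that $\pi^\vee$ appears at the conjugate place, so that no single equation isolates the root number of $\pi$. The quotient of the target and auxiliary equations removes that place. It shows that the ratio of the two local factors is unchanged by twisting. It then suffices to find one twist for which the ratio is $1$, and we do this by a local computation.

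Let us state the result. Let $G$ be a pinned split connected reductive group, and $P=MN$ a standard maximal parabolic subgroup. The adjoint action of $\hat M$ on the Lie algebra of $\hat N$ is a sum $r_1\oplus\cdots\oplus r_m$ of irreducible representations. Let
$$\iota:M\longrightarrow\mathbb M=\prod_j GL_{n_j}$$
be a homomorphism which respects the pinnings and is an isomorphism on derived groups. We call $(G,M,\iota)$ a *datum*, and we regard $r_i$ as a representation of $\hat{\mathbb M}$ through the dual of $\iota$. If the derived group of $G$ is simply connected, such an $\iota$ exists whenever all simple factors of $M$ have type $A$ (cf. [Kim05]).

**Main Theorem.** *Let $(G,M,\iota)$ be a datum, $\pi$ an irreducible admissible representation of $\mathbb M(F)$, and $\psi$ a non-trivial character of $F$. Then for $1\le i\le m$ we have*
$$\gamma(s,\pi,r_i,\psi)=\gamma(s,r_i\circ\phi_\pi,\psi),$$
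$$L(s,\pi,r_i)=L(s,r_i\circ\phi_\pi),\qquad \epsilon(s,\pi,r_i,\psi)=\epsilon(s,r_i\circ\phi_\pi,\psi).$$

**Corollary.** *Let $\Pi$ be a unitary cuspidal representation of $\mathbb M$ over any number field. The product $L(s,\Pi,r_i)=\prod_\nu L(s,r_i\circ\phi_{\Pi_\nu})$ over all places is meromorphic, and*
$$L(s,\Pi,r_i)=\prod_\nu\epsilon(s,r_i\circ\phi_{\Pi_\nu},\psi_\nu)\cdot L(1-s,\Pi,r_i^\vee).$$

We do not treat non-split groups, or Levi subgroups with a simple factor of another type.

The paper is arranged as follows. Section 2 recalls Shahidi's factors, and Section 3 establishes the functional equation on the Galois side. Section 4 reduces the Main Theorem to supercuspidal representations. Section 5 contains the local computation, and Section 6 the local-global argument.

## NOTATIONS AND FACTS

- We write $\mathcal O$, $\mathfrak p$, $\varpi$, $q$ for the integers, the maximal ideal, a uniformizer and the residue cardinality of $F$. Uniformizers correspond to geometric Frobenius elements. We often use one letter for a group and its $F$-points.
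- The pinning is $(B=TU,\{X_\alpha\}_{\alpha\in\Delta})$. Together with $\psi$ it defines a generic character $\psi_U$ of $U$. The groups and the map $\iota$ are defined over $\mathbb Z$.
- We write $\Delta_M=\Delta\setminus\{\alpha_P\}$, $U_M=U\cap M$, and $Z_M$ for the centre of $M$. A bar denotes the opposite subgroup, and gothic letters denote Lie algebras. For $g\in P$, its component in $M$ is $g_M$.
- Let $\lambda$ be the determinant of $M$ on $\mathfrak n$, and $d=\langle\lambda,\alpha_P^\vee\rangle>0$. The weights of $r_i$ are the coroots $\beta^\vee$ with $\langle\lambda,\beta^\vee\rangle=id$. For a character $\chi$ of $F^\times$ we write $\chi\lambda$ for $\chi\circ\lambda$.
- The $\gamma$-factor of a Weil–Deligne representation depends only on the semisimplification of the underlying representation of $W_F$.
- (Deligne [Del73, Lemme 4.16]) If two representations $V,V'$ of $W_F$ have the same dimension and determinant, then $\gamma(s,V\otimes\chi,\psi)=\gamma(s,V'\otimes\chi,\psi)$ for all $\chi$ of sufficiently large conductor.

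## 2. LOCAL COEFFICIENTS AND LANGLANDS–SHAHIDI FACTORS

In this section we recall the results of [Sha90] in the form in which we use them. See also [Sha10].

**2.1. Local coefficients.** Let $w_0$ be the longest Weyl element of $G$ multiplied on the right by that of $M$. It carries $\Delta_M$ into $\Delta$. Choose a representative $n_0$ with $\mathrm{Ad}(n_0)X_\alpha=X_{w_0\alpha}$ for $\alpha\in\Delta_M$. Then
$$n_0^{-1}Un_0=U_M\bar N,\qquad n_0^{-1}\bar Bn_0=B':=T\bar U_MN.$$

Let $\sigma$ be an irreducible $\psi_U$-generic representation of $M$, with Whittaker functional $\ell$. For $Q=P$ or $\bar P$, let $I_Q(s,\sigma)$ be the normalized induction of $\sigma\otimes|\lambda|^{s/d}$, on which $G$ acts by right translation $R$. These spaces carry Whittaker functionals
$$\Lambda_P(f)=\int_{\bar N}\ell\big(f(\bar nn_0^{-1})\big)\psi_U(n_0\bar nn_0^{-1})^{-1}d\bar n,\qquad \Lambda_{\bar P}(f)=\int_N\ell(f(n))\psi_U(n)^{-1}dn.$$
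The formulas are valid for all $s$ when $f$ is supported in the open cell, which is $P\bar Nn_0^{-1}$ and $\bar PN$ respectively. For $\mathrm{Re}(s)$ large, the integral
$$Jf(g)=\int_{\bar N}f(\bar ng)\,d\bar n$$
converges and intertwines $I_P(s,\sigma)$ with $I_{\bar P}(s,\sigma)$. The local coefficient is the rational function of $q^{-s}$ defined by
$$\Lambda_P=C(s,\sigma)\,\Lambda_{\bar P}\circ J.$$

**2.2. Shahidi's factors.** Let $\pi$ be an irreducible generic representation of $\mathbb M(F)$. The image of $M(F)$ contains $\prod SL_{n_j}(F)$, so $\pi\circ\iota$ is a finite direct sum of irreducible representations. Exactly one of them, $\sigma_\pi$, is $\psi_U$-generic. Its central character is determined by that of $\pi$. By definition, $\gamma(s,\pi,r_i,\psi)$ is Shahidi's factor for $\sigma_\pi$.

We need the following properties. We normalize $r_i$ and $\psi$ so that (S1) holds as written.

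- **(S1)** (Rank one [Sha90, Section 3]) If $M=T$, then $m=1$ and $\gamma(s,\pi,r_1,\psi)$ is Tate's factor for $\sigma_\pi\circ\alpha_P^\vee$.
- **(S2)** (Local coefficients [Sha90, Theorem 3.5]) We have
$$C(s,\sigma_\pi)=\kappa\prod_{i=1}^m\gamma(is,\pi,r_i,\psi),$$
where $\kappa\ne0$ depends on $\pi$ only through its central character. This factor absorbs the choices of measures, of Weyl representatives, and between $\psi$ and $\bar\psi$.
- **(S3)** (Multiplicativity [Sha90, Theorem 3.5]) Suppose that $\pi$ embeds in the representation induced from a generic representation $\pi'$ of a standard Levi subgroup $\mathbb M'$. Put $M'=\iota^{-1}(\mathbb M')$. Then $r_i|_{\hat{\mathbb M}'}$ is a direct sum of representations $r'$ attached to data $(G',M',\iota)$, with $G'$ a Levi subgroup of $G$, and
$$\gamma(s,\pi,r_i,\psi)=\prod_{r'}\gamma(s,\pi',r',\psi).$$
- **(S4)** (Induction [Sha90, Proposition 4.1 and Section 6], [Sha10, Chapter 8]) For $i\ge2$ there is a datum $(G_i,M,\iota)$ with fewer than $m$ constituents whose first constituent is $r_i$. The two resulting definitions of $\gamma(s,\pi,r_i,\psi)$ agree.
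- **(S5)** (Variation [Sha90], [Hen10, Section 2]) Twisting $\pi$ by an unramified character shifts $s$ in the same way in $\gamma(s,\pi,r_i,\psi)$ and in $\gamma(s,r_i\circ\phi_\pi,\psi)$. The two factors also change in the same way when $\psi$ is changed.
- **(S6)** (Functional equation [Sha90, Theorem 3.5]) Let $\Pi$ be a unitary cuspidal representation of $\mathbb M$ over a number field, and $\Psi$ a non-trivial global additive character. For every sufficiently large finite set $S$ of places, $L^S(s,\Pi,r_i)$ is meromorphic and
$$L^S(s,\Pi,r_i)=\prod_{\nu\in S}\gamma(s,\Pi_\nu,r_i,\Psi_\nu)\cdot L^S(1-s,\Pi,r_i^\vee).$$

To obtain (S6) in this form, compose the cusp forms in $\Pi$ with $\iota$. The resulting space of cusp forms on $M$ has a non-zero Whittaker coefficient. It therefore has a globally generic irreducible summand, whose local components are the $\sigma_{\Pi_\nu}$. Shahidi's theorem applies to this summand.

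**2.3. The defect.** If $(G,M,\iota)$ is a datum, so is $(G,M,(\iota,\lambda))$, with $\mathbb M\times GL_1$ in place of $\mathbb M$. For a character $\chi$ of $F^\times$ we have
$$\sigma_{\pi\boxtimes\chi}=\sigma_\pi\otimes\chi\lambda,\qquad r_i\circ\phi_{\pi\boxtimes\chi}=(r_i\circ\phi_\pi)\otimes\chi^{id}.$$
We define the *defect*
$$D_i(s,\pi,\chi)=\frac{\gamma(s,\pi\boxtimes\chi,r_i,\psi)}{\gamma\big(s,(r_i\circ\phi_\pi)\otimes\chi^{id},\psi\big)}.$$
It is a non-zero rational function of $q^{-s}$. By (S5) it does not depend on $\psi$.

## 3. COMPATIBLE SYSTEMS AND FUNCTIONAL EQUATIONS

Let $\dot F$ be an imaginary CM field, with maximal totally real subfield $\dot F^+$ and quadratic character $\delta$ of $\dot F/\dot F^+$. We use the terminology of [BGGT14, Sections 2.1 and 5.1], and take for $\Psi$ the standard additive character used there. We write $\varepsilon$ for the cyclotomic character.

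**3.1. Two known results.** Let $\mathsf c$ be a complex conjugation. An $l$-adic representation $\rho$ of $G_{\dot F}$ and a character $\mu$ of $G_{\dot F^+}$ form a *totally odd polarized* pair if $\mu$ takes the value $-1$ on all complex conjugations, and there is a non-degenerate symmetric bilinear form with
$$\langle\rho(g)x,\rho(\mathsf cg\mathsf c)y\rangle=\mu(g)\langle x,y\rangle\qquad(g\in G_{\dot F}).$$

**Theorem 3.1.1.** ([BGGT14, Theorem 2.1.1], [PT15, Section 1]) *Let $\Pi$ be a regular algebraic, conjugate self-dual, cuspidal representation of $GL_n(\mathbb A_{\dot F})$. There is a regular compatible system $\mathcal R_\Pi$, strictly pure of weight $n-1$, such that*
$$\mathrm{WD}_\nu(\mathcal R_\Pi)=\phi_{\Pi_\nu}\otimes|\cdot|^{(1-n)/2}$$
*at every finite place $\nu$. Its Hodge–Tate numbers are given by the weight of $\Pi$, and $(\mathcal R_\Pi,\varepsilon^{1-n}\delta^n)$ is totally odd polarized.*

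**Theorem 3.1.2.** (Patrikis–Taylor [PT15, Corollary 2.2]) *Let $\mathcal R$ be a weakly compatible system over $\dot F$ which is pure, regular and totally odd polarized. Then $\mathcal R$ is strictly pure. Its completed $L$-function is meromorphic and satisfies*
$$\Lambda(\mathcal R,s)=\epsilon(\mathcal R,s)\Lambda(\mathcal R^\vee,1-s).$$

Here the factors at finite places are those of $\mathrm{WD}_\nu(\mathcal R)$. Since $\dot F$ is totally imaginary, the factors at infinity depend only on the Hodge–Tate numbers. No irreducibility is assumed.

**3.2. The functional equation for $r_i$.** Fix a datum and put $r=r_i$. It is an irreducible representation of $\hat{\mathbb M}$. Its weights have multiplicity one: two of the coroots $\beta^\vee$ differ by an element of the coroot lattice of $M$, on which $\iota$ is injective.

We may therefore choose integers $\mathbf k=(k_{j,1}>\cdots>k_{j,n_j})_j$ such that, regarded as a cocharacter of the diagonal torus of $\hat{\mathbb M}$, $\mathbf k$ takes distinct values on the weights of $r$. Indeed, only finitely many hyperplanes must be avoided. Fix also a CM type of $\dot F$.

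**Proposition 3.2.1.** *Let $\Pi=\boxtimes_j\Pi_j$, where $\Pi_j$ is as in Theorem 3.1.1 and has Hodge–Tate numbers $k_{j,1},\dots,k_{j,n_j}$ at every embedding in the CM type. There is a non-zero meromorphic function $\gamma_\infty(s)$ with the following property. For every Hecke character $\omega$ of $\dot F$ of finite order, and every sufficiently large finite set $S$ of places,*
$$L^S(s,\Pi,r\otimes\omega)=\gamma_\infty(s)\prod_{\nu\in S,\ \nu\nmid\infty}\gamma\big(s,(r\circ\phi_{\Pi_\nu})\otimes\omega_\nu,\Psi_\nu\big)\cdot L^S(1-s,\Pi,r^\vee\otimes\omega^{-1}).$$

*Proof.* The representation $r$ is defined over $\mathbb Q$. Let $\rho_j$ be the members of $\mathcal R_{\Pi_j}$, and put $\rho=(\rho_j)_j$. The representations $(r\circ\rho)\otimes\omega$ form a weakly compatible system $\mathcal R$. We check the hypotheses of Theorem 3.1.2.

*Purity.* Let the centre of $\hat{\mathbb M}$ act on $r$ by $(z_j)\mapsto\prod z_j^{d_j}$. Then $\mathcal R$ is pure of weight $\mathsf w=\sum d_j(n_j-1)$.

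*Regularity.* At an embedding in the CM type, the Hodge–Tate numbers are the values of $\mathbf k$ on the weights of $r$, so they are distinct. At the conjugate embedding they are obtained by $h\mapsto\mathsf w-h$ [PT15, Lemma 1.2].

*Polarization.* In an orthonormal basis for the symmetric form of $\rho_j$, we have
$${}^t\rho_j(g)\,\rho_j(\mathsf cg\mathsf c)=\varepsilon(g)^{1-n_j}.$$
Realize $r$ over $\mathbb Q$ inside a tensor product of standard representations and powers of determinants. The standard form on this tensor product is positive definite. It therefore restricts to a non-degenerate symmetric form on $r$, and $\langle r(h)x,y\rangle=\langle x,r({}^th)y\rangle$. It follows that
$$\langle r(\rho(g))x,\ r(\rho(\mathsf cg\mathsf c))y\rangle=\varepsilon(g)^{-\mathsf w}\langle x,y\rangle.$$
After twisting by $\omega$, the multiplier becomes $\varepsilon(g)^{-\mathsf w}\omega(g)\omega(\mathsf cg\mathsf c)$. This is the restriction to $G_{\dot F}$ of
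$$\mu=\varepsilon^{-\mathsf w}\,\delta^{\mathsf w+1}\,(\omega\circ\mathrm{Ver}),$$
where $\mathrm{Ver}$ is the transfer from $G_{\dot F^+}^{ab}$ to $G_{\dot F}^{ab}$. The transfer of a complex conjugation is its square, which is trivial. So $\mu$ is $-1$ on all complex conjugations, and $(\mathcal R,\mu)$ is totally odd polarized.

By Theorem 3.1.1,
$$\mathrm{WD}_\nu(\mathcal R)=(r\circ\phi_{\Pi_\nu})\otimes\omega_\nu|\cdot|^{-\mathsf w/2}.$$
Now apply Theorem 3.1.2 at $s+\mathsf w/2$. The factor at infinity does not depend on $\omega$, because the Hodge–Tate numbers do not. $\square$

It is essential that $\omega$ is not required to be conjugate self-dual. Its components at two conjugate places can be chosen independently.

## 4. FACTORS OF PARABOLICALLY INDUCED REPRESENTATIONS

**4.1. Borel subgroup.**

**Lemma 4.1.1.** *If $\pi$ is a generic constituent of a principal series, then $D_i(s,\pi,\chi)=1$ for all $i$ and $\chi$.*

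*Proof.* The representation $\pi\boxtimes\chi$ embeds in a principal series. By (S3) and (S1), its $\gamma$-factor is the product of the Tate factors of the characters which make up the semisimplification of $(r_i\circ\phi_\pi)\otimes\chi^{id}$. $\square$

**4.2. Parabolic subgroups.**

**Proposition 4.2.1.** *Suppose that $D_i(s,\pi,1)=1$ for all data, all $i$ and all supercuspidal $\pi$. Then the Main Theorem holds.*

*Proof.* A generic $\pi$ embeds in a representation induced from a supercuspidal $\pi'$. The parameters $\phi_\pi$ and $\phi_{\pi'}$ have the same semisimplification on $W_F$. So (S3) gives the equality of $\gamma$-factors for $\pi$.

Suppose that $\pi$ is tempered, hence generic. By definition [Sha90, Section 7], $L(s,\pi,r_i)^{-1}$ is the polynomial in $q^{-s}$ with constant term $1$ which has the same zeros as $\gamma(s,\pi,r_i,\psi)$. The parameter $V=r_i\circ\phi_\pi$ is tempered. So $L(s,V)$ has its poles in $\mathrm{Re}(s)\le0$, and $L(1-s,V^\vee)$ has its poles in $\mathrm{Re}(s)\ge1$. There is thus no cancellation in
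$$\gamma(s,V,\psi)=\epsilon(s,V,\psi)\,L(1-s,V^\vee)/L(s,V).$$
Hence $L(s,\pi,r_i)=L(s,V)$. The same holds for $\pi^\vee$, and the equality of $\epsilon$-factors follows.

A general $\pi$ is the Langlands quotient of a representation induced from an essentially tempered $\pi'$. Its three factors are defined in [Sha90, Section 7] as the products, over the $r'$ of (S3), of the factors of $\pi'$. Since $\phi_\pi$ is $\phi_{\pi'}$ composed with the inclusion of the dual Levi subgroup, the Artin factors are given by the same products. $\square$

## 5. LOCAL COEFFICIENTS AT A RAMIFIED TWIST

For a large integer $k$, put $t=\varpi^{-2k}$. Choose a character $\chi_k$ of $F^\times$ of finite order with
$$\chi_k(\exp z)=\psi(tz)\qquad(z\in\mathfrak p^k).$$
For each fixed $n\ne0$, the conductor of $\chi_k^n$ tends to infinity with $k$. In this section we prove the following.

**Proposition 5.0.1.** *Let $\sigma_1,\sigma_2$ be irreducible $\psi_U$-generic representations of $M$ with the same central character. For all large $k$,*
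$$C(s,\sigma_1\otimes\chi_k\lambda)=C(s,\sigma_2\otimes\chi_k\lambda).$$

This is a form of the stability of local coefficients, which is proved for certain Levi subgroups in [CPSS08, CST17, DS26] by means of Bessel functions. We argue instead with test vectors which transform by a character of a small congruence subgroup. Such vectors go back to Howe and Rodier [How74, Rod75]. The nilpotence argument in Lemma 5.2.1 is Howe's, and the transversality in Lemma 5.1.1 is familiar from Kostant's work [Kos78]. We were also guided by the microlocal viewpoint of [NV21].

**5.1. The critical point.** Fix a non-degenerate invariant symmetric form $(\ ,\ )$ on $\mathfrak g$. Define $H$ in the centre of $\mathfrak m$ by $(H,X)=d\lambda(X)$ for $X\in\mathfrak m$. For a root $\beta$, the number $\beta(H)$ is a non-zero multiple of $\langle\lambda,\beta^\vee\rangle$. So the centralizer of $H$ in $G$ is $M$.

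If $Y\in\mathfrak m$ is nilpotent, then $\mathrm{ad}(H+Y)$ is invertible on each graded piece of $\bar{\mathfrak n}$. Hence
$$\mathrm{Ad}(\bar N)(H+Y)=H+Y+\bar{\mathfrak n}.\tag{1}$$

Let $e=\sum_{\alpha\in\Delta}e_{-\alpha}$, where $e_{-\alpha}\in\mathfrak g_{-\alpha}$ and $(e_{-\alpha},X_\alpha)=1$. Let $e_M$ be its component in $\mathfrak m$. Then $\psi_U(\exp X)=\psi((e,X))$ for $X\in\mathfrak u$. By the choice of $n_0$,
$$(e,\mathrm{Ad}(n_0)X)=(e,X)\qquad(X\in\mathfrak u_M).\tag{2}$$

**Lemma 5.1.1.** *There are $u_1\in U$, $y\in\bar N$ and $b\in B'$ such that $x=n_0^{-1}u_1$ and $\eta=\mathrm{Ad}(x)(H+e)$ have the following properties.*

(i) *$y=bx$ and $\eta=\mathrm{Ad}(b^{-1})(H+e_M)$.*

(ii) *$(\eta,X)=(H,X)$ for $X\in\mathfrak b'$, and $(\eta,X)=(e,\mathrm{Ad}(n_0)X)$ for $X\in\mathfrak u_M+\bar{\mathfrak n}$.*

(iii) *$b_M\in Z_M\bar U_M$.*

*Proof.* By (1) there is $y\in\bar N$ with $\mathrm{Ad}(y)(H+e)=H+e_M$. This element lies in $\mathfrak b'$, so $\mathrm{Ad}(n_0y)(H+e)\in\bar{\mathfrak b}$.

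By the Bruhat decomposition, $n_0y\in\bar Bwu_1$ for some Weyl element $w$ and some $u_1\in U$. Then $\mathrm{Ad}(u_1)(H+e)$ lies both in $w^{-1}\bar{\mathfrak b}$ and in $e+\mathfrak b$. So $w^{-1}\bar{\mathfrak b}$ contains every negative simple root space, which forces $w=1$. Thus $y\in n_0^{-1}\bar Bu_1=B'x$, and (i) follows.

By (i), $\eta-H$ lies in the nilradical of $\mathfrak b'$. This gives the first half of (ii). For the second half, $\mathrm{Ad}(n_0)X$ lies in $\mathfrak u$. On $\mathfrak u$ the linear form $(H+e,\cdot)$ equals $(e,\cdot)$ and is $U$-invariant.

Write $b_M=\tau\bar u$ with $\tau\in T$ and $\bar u\in\bar U_M$. For $\alpha\in\Delta_M$, (i) gives $(\eta,X_\alpha)=\alpha(\tau)$, whereas (ii) and (2) give $(\eta,X_\alpha)=1$. Hence $\tau\in Z_M$. $\square$

Let $a\in T$ be the value at $\varpi^{-k}$ of the sum of the positive coroots, so that $\alpha(a)=t$ for all $\alpha\in\Delta$. Put $\psi_k(u)=\psi_U(aua^{-1})$. Then $\psi_k(\exp X)=\psi(t(e,X))$ for $X\in\mathfrak u$.

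Fix an integer $c\ge0$. For $k$ large compared with $c$, the principal congruence subgroup
$$K=K_{k,c}=\exp\big(\varpi^{2k-c}\mathfrak g(\mathcal O)\big)$$
is normal in $G(\mathcal O)$ and has an Iwahori decomposition. The non-linear terms of the Campbell–Hausdorff series on this lattice have valuation at least $4k-2c-O(1)$. So, for $k$ large,
$$\theta(\exp X)=\psi(t(\eta,X))$$
is a character of $K$. By Lemma 5.1.1(ii) and (2), we have
$$\begin{aligned}&\theta=1\ \text{ on }K\cap N,&&\theta=\chi_k\lambda\ \text{ on }K\cap T\bar U_M,\\&\theta=\psi_k\ \text{ on }K\cap U_M,&&\theta(\bar n)=\psi_k(n_0\bar nn_0^{-1})\ \text{ for }\bar n\in K\cap\bar N.\end{aligned}\tag{3}$$

**5.2. Supports of eigenfunctions.** For $j=1,2$, let $\ell_j$ be a Whittaker functional on $\sigma_j$. Fix $v_j\in\sigma_j$ with $\ell_j(v_j)=1$.

**Lemma 5.2.1.** *Let $\mathcal V$ be an open neighbourhood of $1$ in $N$. There is $c$ such that the following holds for all large $k$, all $s$ and $j=1,2$. Every $f\in I_{\bar P}(s,\sigma_j\otimes\chi_k\lambda)$ on which $K_{k,c}$ acts by $\theta$ is supported in $\bar P\mathcal Vx^{-1}$.*

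*Proof.* Let $g\in G(\mathcal O)$ be such that $f(g)\ne0$. Write
$$\mathrm{Ad}(g)\eta=Y^+(g)+H+Y(g)+Y^-(g),$$
with $Y^+\in\mathfrak n$, $Y\in\mathfrak m$ and $Y^-\in\bar{\mathfrak n}$. Since $g$ normalizes $K$, we have
$$f(\exp X\cdot g)=\psi\big(t(\mathrm{Ad}(g)\eta,X)\big)f(g)\qquad\big(X\in\varpi^{2k-c}\mathfrak g(\mathcal O)\big).$$

Take first $X\in\bar{\mathfrak n}$. The left side is then $f(g)$, so $Y^+(g)=O(|\varpi|^c)$, with an absolute implied constant.

Take next $X\in\mathfrak m$. We have $\chi_k\lambda(\exp X)=\psi(t(H,X))$. So $K\cap M$ acts on the vector $f(g)$ of $\sigma_j$ by the character
$$\vartheta(\exp X)=\psi\big(t(Y(g),X)\big).$$
The projection onto the $\vartheta$-eigenspace of $\sigma_j$ is thus non-zero. The translates of $v_j$ span $\sigma_j$, so this projection is non-zero on some $\sigma_j(h)v_j$ with $h\in M$. Then $\vartheta$ is trivial on the stabilizer of $\sigma_j(h)v_j$ in $K\cap M$.

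Put $L=\mathfrak m(\mathcal O)$, and let $L^*$ be its dual with respect to $\psi((\ ,\ ))$. Fix a large $c_0$ such that $\exp(\varpi^{c_0}L)$ fixes $v_1$ and $v_2$. The character $X\mapsto\psi(t(Y(g),X))$ is trivial on $\varpi^{2k-c}L\cap\varpi^{c_0}\mathrm{Ad}(h)L$. By duality,
$$Y(g)\in\varpi^cL^*+\mathrm{Ad}(h)\,\varpi^{2k-c_0}L^*.\tag{4}$$

Suppose now that the lemma is false. As $G=\bar PG(\mathcal O)$, we obtain a sequence of elements $g\in G(\mathcal O)$ as above, lying outside $\bar P\mathcal Vx^{-1}$, along which $c$ and $k$ tend to infinity. Let $g_\infty$ be a limit point. It lies outside the open set $\bar P\mathcal Vx^{-1}$, and $Y^+(g_\infty)=0$.

By (4), $Y(g_\infty)$ is a limit of $M$-conjugates of elements which tend to $0$. All invariant polynomials on $\mathfrak m$ without constant term therefore vanish on it, so it is nilpotent. By (1), the semisimple part of $\mathrm{Ad}(g_\infty)\eta$ is $\mathrm{Ad}(\bar n)H$ for some $\bar n\in\bar N$. By Lemma 5.1.1(i), it is also $\mathrm{Ad}(g_\infty b^{-1})H$. Hence $g_\infty b^{-1}\in\bar nM$, and
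$$g_\infty\in\bar Pb=\bar Pyx^{-1}=\bar Px^{-1}.$$
This is a contradiction. $\square$

**5.3. Proof of Proposition 5.0.1.** We write $\doteq$ for equality up to a non-zero factor which is the same for $j=1$ and $j=2$.

**Whittaker functions.** Let $\omega$ be the common central character, and let $T^0$ be a compact open subgroup of $T$ fixing $v_1$ and $v_2$. The set $\mathcal C=U_MZ_MT^0\bar U_M$ is open in $M$. It contains $1$, and it contains $b_M$ by Lemma 5.1.1(iii). Put
$$W_{j,k}(h)=\ell_j\big(\sigma_j(aha^{-1})v_j\big).$$
Conjugation by $a$ contracts $\bar U_M$ as $k\to\infty$. So on any fixed compact subset of $\mathcal C$ we have, for $k$ large,
$$W_{j,k}(uz\tau\bar u)=\psi_k(u)\,\omega(z)\qquad(u\in U_M,\ z\in Z_M,\ \tau\in T^0,\ \bar u\in\bar U_M).\tag{5}$$
The right side does not depend on $j$.

**Choice of neighbourhoods.** The product map $P\times\bar N\to G$ is an open embedding, and $x=b^{-1}y$. We may therefore choose a compact open subgroup $K^0$ of $G$, a compact open neighbourhood $\mathcal V$ of $1$ in $N$, and a compact set $\Omega\subset\mathcal C$ containing $1$, with the following properties:

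- $\Omega(K^0\cap M)\subset\mathcal C$;
- for $\kappa\in K^0$ and $n\in\mathcal V$, we have $\kappa xn^{-1}=g^{-1}\bar n$ with $g\in P$, $g_M\in\Omega$, and $\bar n$ in a fixed compact subset of $\bar N$.

Take $c$ as in Lemma 5.2.1 for this $\mathcal V$. Then take $k$ so large that the lemma applies, that $K\subset K^0$, that $K\cap T\subset T^0$, and that (5) holds on $\Omega(K^0\cap M)$.

**Test vectors.** Using the Haar measure of mass one, put
$$v_j^\sharp=\int_{K\cap M}\theta(h)^{-1}\chi_k\lambda(h)\,\sigma_j(ha^{-1})v_j\,dh.$$
The group $K\cap M$ acts on this vector by $\theta$ in the representation $\sigma_j\otimes\chi_k\lambda$. Also $\theta$ is trivial on $K\cap N$. So there is a unique $f_j\in I_P(s,\sigma_j\otimes\chi_k\lambda)$ which is supported on $PK$ and satisfies $f_j(\kappa)=\theta(\kappa)v_j^\sharp$ for $\kappa\in K$. For $h'\in M$,
$$\ell_j\big(\sigma_j(ah')v_j^\sharp\big)=\int_{K\cap M}\theta(h)^{-1}\chi_k\lambda(h)\,W_{j,k}(h'h)\,dh.\tag{6}$$
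By (5), this is independent of $j$ when $h'\in\Omega$. For $h'=1$, the Iwahori decomposition together with (3) and (5) shows that the integrand is $1$. Thus
$$\ell_j\big(\sigma_j(a)v_j^\sharp\big)=1.$$

We now evaluate both sides of $\Lambda_P=C\,\Lambda_{\bar P}\circ J$ on $R(ax^{-1})f_j$, for $\mathrm{Re}(s)$ large.

**The left side.** Put $a'=n_0^{-1}an_0$. Every $\alpha\in\Delta_M$ takes the value $t$ on both $a$ and $a'$, so $a'a^{-1}\in Z_M$. We have $ax^{-1}=(au_1^{-1}a^{-1})\,n_0a'$, and $R(n_0a')f_j$ is supported in the open cell. Using the equivariance of $\Lambda_P$ under $U$, and then conjugating the variable by $a'$, we get
$$\begin{aligned}\Lambda_P\big(R(ax^{-1})f_j\big)&\doteq\int_{\bar N}\ell_j\big(f_j(\bar na')\big)\psi_U(n_0\bar nn_0^{-1})^{-1}d\bar n\\&\doteq\int_{\bar N}\ell_j\big(\sigma_j(a)f_j(\bar n)\big)\psi_k(n_0\bar nn_0^{-1})^{-1}d\bar n.\end{aligned}$$
The integrand is supported on $PK\cap\bar N=K\cap\bar N$, where it equals $1$ by (3). So the left side is non-zero and independent of $j$.

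**The right side.** The group $K$ acts on $Jf_j$ by $\theta$. By Lemma 5.2.1, $R(x^{-1})Jf_j$ is supported in $\bar P\mathcal V$, which lies in the open cell. Conjugating the variable $n$ by $a$, we get
$$\Lambda_{\bar P}\big(R(ax^{-1})Jf_j\big)\doteq\int_{\mathcal V}\int_{\bar N}\ell_j\big(\sigma_j(a)f_j(\bar nnx^{-1})\big)\psi_k(n)^{-1}\,d\bar n\,dn.$$
The integrand vanishes unless $\bar nnx^{-1}=g\kappa$ with $g\in P$ and $\kappa\in K$. In that case $\kappa xn^{-1}=g^{-1}\bar n$, so $g_M\in\Omega$. The integrand is then a scalar independent of $j$, multiplied by the value of (6) at $h'=g_M$. So the double integral is independent of $j$.

It follows that the two local coefficients agree for $\mathrm{Re}(s)$ large. Being rational functions of $q^{-s}$, they agree identically. $\square$

## 6. FACTORS OF SUPERCUSPIDAL REPRESENTATIONS

**6.1. Globalization.**

**Lemma 6.1.1** (Globalization of the field). *There is an imaginary CM field $\dot F$, unramified over $\dot F^+\ne\mathbb Q$ at all finite places, with a place $\nu_0$ which is split over $\dot F^+$ and satisfies $\dot F_{\nu_0}\cong F$.*

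*Proof.* Let $E$ be an imaginary quadratic field in which $p$ splits. By weak approximation and Krasner's lemma, there is a totally real field $\dot F^+$ of even degree with two properties. One of its completions above $p$ is $F$, and each of its completions above a prime $l$ ramified in $E$ is $E_l$. Take $\dot F=\dot F^+E$. $\square$

We fix a CM type of $\dot F$. The next lemma is standard, and we include the proof because the weight must be prescribed.

**Lemma 6.1.2** (Globalization of representations). *Let $\pi$ be a supercuspidal representation of $GL_n(F)$, and let $k_1>\cdots>k_n$ be integers. There is a regular algebraic, conjugate self-dual, cuspidal representation $\Pi$ of $GL_n(\mathbb A_{\dot F})$ such that*

- *$\Pi_{\nu_0}$ is an unramified twist of $\pi$;*
- *the Hodge–Tate numbers at every embedding in the CM type are $k_1,\dots,k_n$.*

*Proof.* Let $\mathbf U$ be the unitary group over $\dot F^+$ of the form $\sum z_i\bar z_i$. It is compact at infinity and quasi-split at all finite places. At the place $v_0$ below $\nu_0$ it is $GL_n(F)$. Let $\xi$ be the irreducible representation of $\mathbf U(\dot F^+\otimes\mathbb R)$ whose weight corresponds to the given Hodge–Tate numbers.

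Choose a torsion-free compact open subgroup of the finite adelic points away from $v_0$, and let $\Gamma$ be its intersection with $\mathbf U(\dot F^+)$. Then $\Gamma$ is a torsion-free cocompact lattice in $GL_n(F)$. Consider the space $\mathcal A$ of smooth functions $\varphi:GL_n(F)\to\xi^\vee$ with $\varphi(\gamma g)=\gamma\varphi(g)$ for $\gamma\in\Gamma$. It is unitary and admissible. Its irreducible summands are $v_0$-components of automorphic representations of $\mathbf U$ with component $\xi$ at infinity.

Every compact open subgroup of $GL_n(F)$ acts freely on $\Gamma\backslash GL_n(F)$. So $\mathcal A$ contains every irreducible smooth representation of such a subgroup. In particular it contains a Bushnell–Kutzko type for $\pi$. An irreducible representation containing this type is an unramified twist of $\pi$ [BK93, Section 6.2].

We thus have an automorphic representation of $\mathbf U$ with the required components at $v_0$ and at infinity. By Labesse [Lab11, Corollaire 5.3], it has a base change $\Pi$ which is an isobaric sum of conjugate self-dual discrete representations, and which is compatible with it at the archimedean and the split places. Since $\Pi_{\nu_0}$ is supercuspidal, $\Pi$ is cuspidal. $\square$

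We have no control over $\Pi$ at its other ramified places, and we shall need none.

**6.2. Comparison of two global equations.**

**Proposition 6.2.1.** *Let $\pi$ be a supercuspidal representation of $\mathbb M(F)$. For every $i$ and every character $\chi$ of $F^\times$ of finite order,*
$$D_i(s,\pi,\chi)=D_i(s,\pi,1).$$

*Proof.* Choose $\mathbf k$ for $r_i$ as in Section 3.2, and apply Lemma 6.1.2 to each factor of $\pi$. We obtain a cuspidal representation $\Pi$ of $\mathbb M(\mathbb A_{\dot F})$ to which Proposition 3.2.1 applies. By (S5), we may replace $\pi$ by its unramified twist $\Pi_{\nu_0}$.

Let $S_0$ be the set of finite places $\nu\ne\nu_0$ at which $\Pi$ is ramified. If $\pi$ is ramified, it contains the conjugate of $\nu_0$.

Let $\dot\chi$ be any Hecke character of finite order. Its components at infinity are trivial, since $\dot F$ is totally imaginary. Apply (S6) to $\Pi\boxtimes\dot\chi$, and Proposition 3.2.1 to $\omega=\dot\chi^{id}$, with the same large set $S$. The partial $L$-functions in the two equations coincide, so the two products of local factors are equal. At a finite place outside $S_0\cup\{\nu_0\}$, the defect is $1$ by Lemma 4.1.1, however ramified $\dot\chi$ may be. Therefore
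$$D_i(s,\pi,\dot\chi_{\nu_0})\prod_{\nu\in S_0}D_i(s,\Pi_\nu,\dot\chi_\nu)=A(s),$$
where
$$A(s)=\gamma_\infty(s)\prod_{\nu\mid\infty}\gamma(s,\Pi_\nu,r_i,\Psi_\nu)^{-1}$$
does not depend on $\dot\chi$.

**Picking characters I.** Take $\dot\chi=1$. This gives
$$D_i(s,\pi,1)\prod_{\nu\in S_0}D_i(s,\Pi_\nu,1)=A(s).\tag{AUXILIARY}$$

**Picking characters II.** By the Grunwald–Wang theorem [AT68, Chapter X], there is a Hecke character $\dot\chi$ of finite order with $\dot\chi_{\nu_0}=\chi$ and $\dot\chi_\nu=1$ for all $\nu\in S_0$. We do not prescribe its order, so no exceptional case arises. This gives
$$D_i(s,\pi,\chi)\prod_{\nu\in S_0}D_i(s,\Pi_\nu,1)=A(s).\tag{TARGET}$$

The product over $S_0$ is the same in the two equations, and it is not identically zero. Dividing (TARGET) by (AUXILIARY) proves the proposition. $\square$

**6.3. End of the proof.** By Proposition 4.2.1, it remains to show that $D_i(s,\pi,1)=1$ for supercuspidal $\pi$. We argue by induction on $m$. For $i\ge2$, the assertion follows from (S4) and the induction hypothesis.

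Let $\pi'$ be a generic constituent of a principal series of $\mathbb M(F)$ with the same central character as $\pi$. Then $\sigma_\pi$ and $\sigma_{\pi'}$ have the same central character. By Proposition 5.0.1 and (S2), we have for large $k$
$$\prod_{i=1}^m\gamma(is,\pi\boxtimes\chi_k,r_i,\psi)=\prod_{i=1}^m\gamma(is,\pi'\boxtimes\chi_k,r_i,\psi).$$

The character $\det r_i$ of $\hat{\mathbb M}$ is a product of powers of determinants. So $r_i\circ\phi_\pi$ and $r_i\circ\phi_{\pi'}$ have the same determinant. By Deligne's lemma, we have for large $k$ and every $i$
$$\gamma\big(s,(r_i\circ\phi_\pi)\otimes\chi_k^{id},\psi\big)=\gamma\big(s,(r_i\circ\phi_{\pi'})\otimes\chi_k^{id},\psi\big).$$

Fix one such $k$. These two identities and Lemma 4.1.1 give
$$\prod_{i=1}^mD_i(is,\pi,\chi_k)=\prod_{i=1}^mD_i(is,\pi',\chi_k)=1.$$
By Proposition 6.2.1, we may replace $\chi_k$ by the trivial character on the left. The terms with $i\ge2$ are then equal to $1$, and so $D_1(s,\pi,1)=1$. This proves the Main Theorem.

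The Corollary follows from the Main Theorem and (S6), since Shahidi's factors are the Artin factors at the archimedean places [Sha90, Theorem 3.5]. $\square$
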